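\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks
\begin{document}

\title{On the uniqueness of hollow vortex rings and their limiting jet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an axially symmetric hollow vortex ring in $\R^3$, thin or thick, is determined up to dilation and translation by the ratio of its speed to the fluid speed on its surface. All such rings lie on one smooth curve. It starts from the thin rings of Hicks. At its other end we obtain the flow of a round jet penetrating an unbounded stream.
\end{abstract}

\section{Introduction and main results}

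Vortex rings are among the oldest traveling waves studied in hydrodynamics, but their uniqueness is understood in few cases. This paper concerns rings whose core is a cavity at constant pressure. Let $(r,z)$ be cylindrical coordinates and $\Pi=\{r>0\}$ the meridian half plane. Let $K\subset\Pi$ be a compact set bounded by a smooth Jordan curve, and $T\subset\R^3$ the solid torus it generates. A \emph{hollow vortex ring} is such a set together with an axially symmetric field $u=u^re_r+u^ze_z$, smooth up to $\partial T$, satisfying
\begin{equation}\label{ring}
\left\{\begin{array}{l}
\dv u=0,\quad\operatorname{curl}u=0\quad\text{in }\R^3\setminus T,\\
u\cdot\nu=0,\quad|u|=q\quad\text{on }\partial T,\\
u\to-We_z\quad\text{at infinity.}
\end{array}\right.
\end{equation}
Here $\nu$ points into the fluid, $q>0$, and $W$ is the speed of the ring. Replacing $u$ by $-u$, we may assume $W\ge0$. Writing $u=(v_z,-v_r)/r$, we obtain the one phase free boundary problem
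\begin{equation}\label{fb}
\left\{\begin{array}{l}
Lv:=v_{rr}-r^{-1}v_r+v_{zz}=0\quad\text{in }\Pi\setminus K,\\
v=0,\quad|\nabla v|=qr\quad\text{on }\partial K,\\
v=k\quad\text{on }\{r=0\},
\end{array}\right.
\end{equation}
with a flux constant $k$. The dilation $\lambda^2v(x/\lambda)$ preserves $W$ and $q$ and multiplies $k$ by $\lambda^2$.

\medskip

Thin hollow rings were computed formally by Hicks \cite{Hicks} in 1884. The planar analogue, a pair of hollow vortices, was solved by Pocklington \cite{Po} using conformal maps, which are not available for \eqref{fb}. Meyer and Seis \cite{MS} gave the first rigorous construction of hollow rings. Their rings are thin, and are unique among cross-sections quantitatively close to a disc in a high Sobolev norm. For strong surface tension, thick rings are excluded in \cite{HS}.

For cores filled with uniform potential vorticity, uniqueness is known for Hill's vortex and rings near it \cite{AF1,AF2}, for thin rings \cite{Cao}, and on certain intervals of the flux \cite{QZ}. Closer to our setting, Liu, Wang, Wei and Yang \cite{LWWY} proved nondegeneracy and uniqueness of the two-ended solution of the classical one phase problem. We know of no uniqueness result for \eqref{ring} beyond the local one in \cite{MS}. Our main result settles the question for every speed, with no assumption on the shape, energy or Morse index of the ring.

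\begin{theorem}\label{main}
Let $q>0$ and $W\ge0$.\newline
(I) Any two hollow vortex rings with the same $W$ and $q$ differ by a dilation and a translation along the axis.\newline
(II) Every ring satisfies $0<W<q$ and $k>0$. Its cross-section is symmetric about a horizontal line and has an analytic boundary of positive curvature.\newline
(III) The rings with $q=k=1$ that are even in $z$ form a single smooth curve $W\mapsto K_W$, defined for all $W\in(0,1)$. The circulation increases strictly along it.
\end{theorem}

As $W\to q$ the rings become long. Near the front they converge to the steady flow used to model the penetration of a jet into a fluid of the same density, see \cite{BZ}. The classical existence theorems for axially symmetric cavities and jets \cite{GLS,ACF} require an obstacle or a nozzle, and this flow has neither.

\begin{theorem}\label{jet}
There are a closed unbounded convex set $K_\infty\subset\{r\ge1,\ z\le0\}$, with analytic boundary of positive curvature, and an axially symmetric field $u$ outside the corresponding solid $T_\infty$, with the following properties.\newline
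(I) The first two lines of \eqref{ring} hold with $q=1$.\newline
(II) The inner branch of $\partial K_\infty$ is asymptotic to $r=1$, and $u\to e_z$ as $z\to-\infty$ between this branch and the axis.\newline
(III) $u\to-e_z$ at infinity outside the convex hull of $T_\infty$.\newline
Any sequence $K_{W_j}$ with $W_j\to1$ has a subsequence converging to such a flow after translation and dilation.
\end{theorem}

\begin{remark}
By Bernoulli's law, $W<q$ means that the pressure in the cavity is below the ambient pressure. So there is exactly one ring, up to translation, for each positive speed, pressure deficit and circulation. We make no claim about several cavities, rings without axial symmetry, or the uniqueness of the flow in Theorem \ref{jet}.
\end{remark}

The main obstacle is that rings are saddle points of the energy, so the usual theory of minimizers does not apply. We start from the idea by which Liu, Wang and Wei \cite{LWW} constructed a catenoid type solution of the one phase problem: a saddle point that is monotone on each side of a plane of symmetry behaves like a minimizer on each side. They use this to control mountain pass solutions of regularized problems. They then reach an unbounded solution by letting a parameter degenerate and rescaling.

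We use this idea twice. At the linear level, it forces the nodal domains of a possible degenerate mode to reach the plane of symmetry. The velocity potential of the mode then has a sign, and pairing it with $u^r$ gives a contradiction. Thus every ring is nondegenerate, and uniqueness follows by continuation to $W=0$, in the manner of Frank and Lenzmann \cite{FL}. At the nonlinear level, the scheme of \cite{LWW} shows that the curve extends all the way to $W=q$, and it produces the jet.

Sections \ref{S2} and \ref{S3} contain the mountain pass construction. Section \ref{S4} treats the geometry and nondegeneracy of an arbitrary ring. Theorem \ref{main} is proved in Section \ref{S5} and Theorem \ref{jet} in Section \ref{S6}.

\medskip
\noindent\textit{Notation.} From now on $q=1$ and $x=(r,z)$. The operators $\nabla,\dv,\Delta$ and unmarked integrals refer to these two variables. The Laplacians of $\R^3$ and $\R^5=\R^4\times\R$ on functions of $(r,z)$ are $\Delta_3$ and $\Delta_5$. We extend $v$ by zero to $K$ and write
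\[
v=k+\tfrac12Wr^2-\psi,\qquad\psi=r^2\varphi,\qquad\mu=r^{-1}Lv,\qquad\Gamma=\mu(\Pi).
\]
As in \cite{Ni}, $-\Delta_5\varphi=\mu/r$. For a ring, $\varphi$ is bounded and tends to zero at infinity. Hence it is the Newtonian potential of $\mu/r$ in $\R^5$, and $\varphi=O(|x|^{-3})$. The number $\Gamma$ is the circulation.

\section{Mountain pass solutions of the regularized problems}\label{S2}

In this section and the next, $W\in(0,1)$ is fixed and $k=1$. Constants without a subscript do not depend on $\e$. Take $F\in C^\infty(\R)$ with $F=0$ on $(-\infty,0]$, $F=1$ on $[1,\infty)$, and $F'>0$ in between. For $0<\e<1/4$ put
\[
N=\log(1/\e),\qquad F_\e(t)=F(2+N^{-1}\log t),\qquad f=\tfrac12F_\e',
\]
with $F_\e=0$ for $t\le0$. Then $f$ is supported in $[\e^2,\e]$. Since $F'\ge0$, we have $|F''|^2\le CF'$, and therefore
\begin{equation}\label{tf}
|(tf)'|^2\le CN^{-3}f/t,\qquad t|(tf)'|\le CN^{-2}.
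\end{equation}
These bounds express an approximate dilation invariance, needed in Lemma \ref{interval}. The regularized equation and its second variation are
\begin{equation}\label{reg}
Lv=r^2f(v),\qquad Q_\e(\zeta)=\int\left[r^{-1}|\nabla\zeta|^2+rf'(v)\zeta^2\right].
\end{equation}
The index of $v$ means the Morse index of $Q_\e$ on compactly supported functions.

\begin{lemma}\label{box}
Let $\mu\ge0$ have compact support, and let $-\Delta_5\varphi=\mu/r$, either in a ball with zero boundary values or in $\R^5$ with decay at infinity. Suppose $\varphi$ is locally Lipschitz, even in $z$ and nonincreasing in $|z|$. Then $\varphi\le\Gamma/(4|z|)$. If also $|\nabla v|\le r$, then
\[
\{v\le1/4\}\subset\{1\le r\le4\Gamma/W^2,\ |z|\le\Gamma/(2W)\}.
\]
\end{lemma}

\begin{proof}
Let $m=\psi(r_0,z_0)$. On each line $z=\mathrm{const}$ with $|z|\le|z_0|$, the function $\min(\psi,m)$ passes from $0$ to $m$ on $[0,r_0]$. Testing the equation with it gives
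\[
m\Gamma\ge\int r^{-1}|\nabla\min(\psi,m)|^2\ge4|z_0|m^2/r_0^2.
\]
This is the first claim. Now let $v(r,z)\le1/4$. Then $\varphi(r,z)>W/2$, which bounds $|z|$. The gradient bound gives $v\ge1-r^2/2$, so $r\ge1$. It also gives $v(r,Wr/4)\le(1+Wr^2)/4$. Hence $W/4\le\varphi(r,Wr/4)\le\Gamma/(Wr)$.
\end{proof}

We first work in large balls, as in \cite{AS}. To bound $\Gamma$ we add the dilation as a variable, a device due to Jeanjean \cite{Je}. We use the following form of the mountain pass theorem \cite{LS,Gh}. Suppose a $C^2$ functional on a Hilbert space satisfies the Palais--Smale condition and has Fredholm Hessians at its critical points. If the mountain pass level between two points exceeds the values at both, then this level contains a critical point of Morse index at most one.

\begin{lemma}\label{ball}
There are arbitrarily large balls in $\R^5$, centered at $0$, on which \eqref{reg} has a solution with $\varphi>0$ inside, $\varphi=0$ on the boundary, $\Gamma\le C$, and index at most one.
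\end{lemma}

\begin{proof}
Let $H_R$ consist of the functions of $(r,z)$ in $H^1_0(B_R)$, $B_R\subset\R^5$. Put
\[
\|\varphi\|^2=\int r^3|\nabla\varphi|^2=\int r^{-1}|\nabla\psi|^2,\qquad
J(\varphi)=\|\varphi\|^2-\int r\,(1-F_\e(v)).
\]
Where $v<\e$ we have $\varphi>W/2$ and $r^2\varphi>1/2$, so $r\le C\varphi^{10/3}r^3$. By Sobolev's inequality,
\begin{equation}\label{sob}
J(\varphi)\ge\|\varphi\|^2-C\|\varphi\|^{10/3}.
\end{equation}

Let $\psi_0(r)$ be continuous, equal to $(1+W/2)r^2$ on $[0,1]$ and to $1+Wr^2/2$ on $[1,A]$, affine in $r^2$ on $[A,A^2]$, and zero afterwards. Since $W<1$, for large $A$
\[
\int_0^\infty r^{-1}\psi_0'^2\,dr\le\tfrac12W^2A^2+C<\int_1^Ar\,dr.
\]
Multiply $\psi_0$ by a function of $z$ which equals $1$ on a long interval and falls to $0$ in unit length. This gives $\varphi_*$, independent of $\e$, with $J(\varphi_*)<0$.

For large $R$ define on $\R\times H_R$
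\[
\tilde J(t,\varphi)=J(\varphi(e^{-t}\cdot))+t^2
=e^{3t}\Big\{\|\varphi\|^2-\int r\big[1-F_\e\big(1+e^{2t}r^2(\tfrac W2-\varphi)\big)\big]\Big\}+t^2.
\]
This functional is $C^2$, and its Hessian is an isomorphism plus a compact operator. With $v$ and $\mu=rf(v)\,dr\,dz$ computed from $\varphi(e^{-t}\cdot)$, we have
\begin{equation}\label{poh}
3\tilde J-\partial_t\tilde J=4\int(1-v)\,d\mu+3t^2-2t\ge3\Gamma+3t^2-2t.
\end{equation}
Thus $t$ is bounded along Palais--Smale sequences. So is $\|\varphi\|$, because $0\le F_\e\le1$, and the Palais--Smale condition follows.

By \eqref{sob}, the mountain pass level between $(0,0)$ and $(0,\varphi_*)$ is positive. It is at most $\|\varphi_*\|^2$. Let $(t,\varphi)$ be a critical point at this level with index at most one. Then $\varphi\ne0$, and \eqref{poh} gives $|t|+\Gamma\le C$. The function $\varphi(e^{-t}\cdot)$ solves $-\Delta_5\varphi=f(v)\ge0$ in $B_{Re^t}$ and has the required properties.
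\end{proof}

\begin{proposition}\label{entire}
Equation \eqref{reg} has a solution $v_\e\ge0$ in $\Pi$, with $\varphi_\e$ positive and decaying, such that:\newline
(a) $v_\e$ is even in $z$, and $\partial_zv_\e>0$ for $z>0$;\newline
(b) $\Gamma_\e\le C$, and the index of $v_\e$ is at most one;\newline
(c) $|\nabla v_\e|^2\le r^2F_\e(v_\e)$;\newline
(d) $\{v_\e\le\e\}$ is nonempty and lies in a compact subset of $\Pi$ independent of $\e$.
\end{proposition}

\begin{proof}
By moving planes \cite{GNN}, the functions $\varphi$ of Lemma \ref{ball} are even in $z$ and decreasing in $|z|$. On the nonempty set $\{v\le\e\}$ we have $\varphi>W/2$, so $|z|\le C$ there by Lemma \ref{box}. To bound $r$, compare with the Newtonian potential. With $d=|x-x'|$ and a fixed $e\in S^3$,
\[
\varphi(x)\le C\int r'^2\int_{S^3}\big(d^2+rr'|\omega-e|^2\big)^{-3/2}d\omega\,d\mu(x').
\]
The kernel is at most $C/r$ if $d\ge r/2$, and at most $C(rd)^{-1/2}$ if $d<r/2$. In the latter region $\mu$ has density at most $C_\e r$. Splitting that region at $d=r^{-1/2}$ gives $\varphi\le C_\e r^{-1/4}$ for large $r$. So $\{v\le\e\}$ is bounded independently of the ball.

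Letting the radius tend to infinity, we obtain an entire solution with $\{v\le\e\}\ne\emptyset$ and with (b). The maximum principle gives $v\ge0$ and the strict inequality in (a).

Estimate (c) is of Modica type \cite{Mo}. By \eqref{reg}, the field $u=(v_z,-v_r)/r$ and the function $p=\frac12(F_\e(v)-|u|^2)$ solve the steady Euler equations smoothly in $\R^3$. At infinity $p\to(1-W^2)/2>0$. Suppose $p$ has a negative minimum. Then $u\ne0$ at every minimum point. Near the axis $u$ is irrotational, so $-\Delta_3p\ge0$. Off the axis let $A$ be the $2\times2$ Jacobian of $(u^r,u^z)$. Since $\operatorname{tr}A=-u^r/r$ and $Au=-\nabla p$,
\[
-\Delta_3p=2(u^r/r)^2-2\det A,\qquad|u|^2\det A=-u\cdot\operatorname{adj}(A)\nabla p.
\]
By the strong minimum principle the set of minimum points is open. It is also compact, a contradiction. This proves (c), and (d) follows from Lemma \ref{box}.
\end{proof}

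\section{Asymptotic analysis of $\{v_\e\}$ and regularity of the limiting cavity}\label{S3}

We begin with two facts that will be used for several limits. Let $\sigma$ be an affine function, and work in $\{\sigma>0\}$. The main case is $\sigma=r$. If $\dv(\nabla v/\sigma)=0$, then $w=\sigma^{-1/2}v$ satisfies
\begin{equation}\label{w}
\Delta w=\tfrac34|\nabla\sigma|^2\sigma^{-2}w.
\end{equation}

\begin{lemma}\label{slit}
Let $v\ge0$ be locally Lipschitz, with $\dv(\nabla v/\sigma)=0$ in $\{v>0\}$. Then $\{v=0\}$ is not a point, a closed segment or a closed half line.
\end{lemma}

\begin{proof}
Otherwise take polar coordinates $(\rho,\vartheta)$ at an endpoint, so that $v>0$ for $\rho>0$ small and $|\vartheta|\le3\pi/4$. The function $\rho^{3/4}\cos(2\vartheta/3)$ is a subsolution of \eqref{w} for small $\rho$. A small multiple of it lies below $w$, contradicting the Lipschitz bound.
\end{proof}

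Given $v$ and a function $\chi$, put $u=(v_z,-v_r)/\sigma$ and $p=\frac12(\chi-|u|^2)$. The weak form of the Euler equations is
\begin{equation}\label{euler}
\int\big[\sigma\,u\cdot(DX)u+p\dv(\sigma X)\big]=0\qquad\text{for all }X\in C^1_c(\{\sigma>0\};\R^2).
\end{equation}
We call $(K,v)$ a \emph{convex solution} if $K$ is closed and convex, $v\ge0$ is locally Lipschitz and vanishes on $K$, $\dv(\nabla v/\sigma)=0$ off $K$, and \eqref{euler} holds with $\chi=1-\mathbf 1_K$.

\begin{lemma}\label{smooth}
(i) If $(K,v)$ is a convex solution and $K$ has interior points, then $\partial K$ is analytic, $v$ is smooth up to $\partial K$ from outside, and $|\nabla v|=\sigma$ there.

(ii) Let $(K_j,v_j)$ be convex solutions with weights $\sigma_j$ and $|\nabla v_j|\le\sigma_j$. Suppose $\sigma_j\to\sigma$ and $v_j\to v$ locally uniformly, and $K_j\to K$ locally in Hausdorff distance. Then $(K,v)$ is a convex solution. If $K$ has interior points, the convergence is locally smooth up to the free boundary.
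\end{lemma}

\begin{proof}
In (ii) the gradients converge boundedly, and pointwise off the null set $\partial K$. So \eqref{euler} passes to the limit.

For (i), the same argument applies to a limit $v_0$ of $v(x_0+\rho x)/\rho$, where $x_0\in\partial K$ and $\rho\to0$. It is a convex solution with constant weight $\sigma(x_0)$, and its convex set is the tangent cone of $K$. Thus $v_0\ge0$ is harmonic in a sector of opening $\beta\ge\pi$ and vanishes on the sides. Hence it is a multiple of $\rho^{\pi/\beta}\sin(\pi\vartheta/\beta)$. It is not zero, since \eqref{euler} would then make $\chi$ constant. As $v_0$ is Lipschitz, $\beta=\pi$. Now \eqref{euler} forces $p=0$. Therefore, at every $x_0\in\partial K$,
\[
v(x)=\sigma(x_0)\big((x-x_0)\cdot\nu\big)_++o(|x-x_0|).
\]

So $w$ is a viscosity solution of \eqref{w} with $|\nabla w|=\sigma^{1/2}$ on the free boundary. After rescaling and rotating, it lies between $(x_2-\delta)_+$ and $(x_2+\delta)_+$ in $B_1$. Here $\delta$, the right hand side of the equation, and the Lipschitz seminorm of the boundary datum are as small as we please. Under these hypotheses De Silva's theorem \cite[Theorem 1.1]{DS} says that the free boundary is a $C^{1,\alpha}$ graph in $B_{1/2}$, with a universal bound. The hodograph transform \cite{KN} then gives analyticity and bounds on all derivatives.

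Finally, in (ii) every compact subset of the interior of $K$ lies in $K_j$ for large $j$. So the same flatness holds for $v_j$, and these bounds are uniform in $j$.
\end{proof}

We return to Proposition \ref{entire}. Along a subsequence, $v_\e\to v$ locally uniformly and $\mu_\e\rightharpoonup\mu$. The set $K=\{v=0\}$ is a nonempty compact subset of $\Pi$. Its vertical sections are intervals centered at $z=0$, so $\Pi\setminus K$ is connected. In $\Pi\setminus K$ the convergence is smooth and $Lv=0$. Testing \eqref{reg} with $(\delta-v_\e)_+$, for $\delta<1/2$, and with $\min\{N,\log_+(\e/v_\e)\}$ gives
\begin{equation}\label{tests}
\int_{\{v_\e<\delta\}}\frac{|\nabla v_\e|^2}{r}\le C\delta,\qquad
\int_{\{\e^2<v_\e<\e\}}\frac{|\nabla v_\e|^2}{rv_\e}\le CN.
\end{equation}
The first estimate shows that $\nabla v_\e\to\nabla v$ in $L^2_{loc}$.

\begin{lemma}\label{interval}
The set $S=\{r:v(r,0)=0\}$ is an interval $[a,b]$.
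\end{lemma}

\begin{proof}
Let $Z_\e=2v_\e-x\cdot\nabla v_\e=2+r^2x\cdot\nabla\varphi_\e$. By (b), (d) and the potential representation of $\varphi_\e$, we have $Z_\e\ge1$ outside a fixed compact rectangle $D\subset\Pi$. A computation gives
\[
\big(L-r^2f'(v_\e)\big)Z_\e=-2r^2(tf)'(v_\e).
\]
Let $\xi$ be the restriction of $Z_\e$ to a nodal domain contained in $D$, extended by zero. By \eqref{tf}, \eqref{tests} and the Cauchy--Schwarz inequality,
\begin{equation}\label{almost}
|Q_\e(\xi)|\le C\int_D|(tf)'(v_\e)|\,(v_\e+|\nabla v_\e|)\le C/N.
\end{equation}

Suppose $S$ has a gap. The function $m(r)=v(r,0)/r^2$ rises and falls in the gap, and rises again beyond $\max S$. Off $S$ we have $Z_\e(r,0)\to-r^3m'(r)$. So there are $r_1<r_2<r_3$ outside $S$ at which this limit has signs $-,+,-$. Let $O_i$ be the nodal domain of $Z_\e$ containing $(r_i,0)$. Then $O_1,O_3\subset D$. If $O_1=O_3$, a path in $O_1\cap\{z\ge0\}$ from $(r_1,0)$ to $(r_3,0)$ and its mirror image surround $(r_2,0)$, so $O_2\subset D$. In either case $D$ contains two distinct domains $O_i$. Let $\xi_1,\xi_2$ be the corresponding restrictions of $Z_\e$.

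Along a subsequence $\xi_i\to\xi_i^0$ locally uniformly in $\Pi\setminus K$. The values at the marked points show that the limits are linearly independent. They vanish near the axis, so by unique continuation no nontrivial combination solves $L\xi=0$ in $\Pi\setminus K$. Hence there are $\zeta_1,\zeta_2\in C_c^\infty(\Pi\setminus K)$ with $Q_\e(\xi_i,\zeta_j)\to\delta_{ij}$. By \eqref{almost},
\[
Q_\e(\xi_i-s\zeta_i,\,\xi_j-s\zeta_j)\to-2s\delta_{ij}+s^2\int r^{-1}\nabla\zeta_i\cdot\nabla\zeta_j.
\]
For small $s>0$ this matrix is negative definite, contradicting (b).
\end{proof}

Put $\chi_\e=F_\e(v_\e)$. By (c), $|\nabla\chi_\e|\le2rf(v_\e)$. So we may assume that $\chi_\e\to\chi$ in $L^1_{loc}$, with
\begin{equation}\label{bv}
|D\chi|\le2\mu.
\end{equation}
On $\{\delta<\chi_\e<1-\delta\}$ we have $f(v_\e)\ge c_\delta/(N\e)$, so the measure of this set tends to zero. Thus $\chi$ takes only the values $0$ and $1$. It equals $1$ off $K$, is even in $z$, and is nondecreasing in $|z|$. The Euler equations for $v_\e$ pass to the limit. Hence \eqref{euler} holds with $\sigma=r$, and $p\ge0$ by (c).

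The function $g(r)=\frac12\int(1-\chi)\,dz$ has bounded variation. We choose the representative with $g(r)=\min\{g(r-),g(r+)\}$. Then
\[
U=\{|z|<g(r)\}
\]
is open, $U\subset K$, and $\chi=1-\mathbf 1_U$ almost everywhere. The next lemma uses the one sided minimality that comes from monotonicity, as in \cite[Section 3]{LWW}.

\begin{lemma}\label{onesided}
$K\setminus\{z=0\}\subset\overline U$.
\end{lemma}

\begin{proof}
Let $B$ be a disc with closure in $(\Pi\cap\{z>0\})\setminus\overline U$. Let $Lw_\e=0$ in $B$ and $w_\e=v_\e$ on $\partial B$. Then $v_\e\le w_\e<1+Wr^2/2$ in $\overline B$, and $w_\e$ is a supersolution of \eqref{reg}. A minimizer $\tilde v$ of
\[
\int_B\big[r^{-1}|\nabla\tilde v|^2+rF_\e(\tilde v)\big]\qquad\text{subject to }v_\e\le\tilde v\le w_\e
\]
therefore solves \eqref{reg}, see \cite[Theorem I.2.4]{St}.

The translates $v_\e(r,z+t)$ exceed $\tilde v$ on $\partial B$ for all $t>0$, and in $\overline B$ for large $t$. By the strong maximum principle they do so in $\overline B$ for all $t>0$. Thus $\tilde v=v_\e$. Comparing its energy with that of $w_\e$,
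\[
\int_Br^{-1}|\nabla(v_\e-w_\e)|^2\le\int_Br(1-\chi_\e)\to0.
\]
So $Lv=0$ in the connected set $(\Pi\cap\{z>0\})\setminus\overline U$, and $v>0$ there.
\end{proof}

\begin{lemma}\label{concave}
The function $g$ is concave on each component of $\{g>0\}$.
\end{lemma}

\begin{proof}
Otherwise some component contains points $r_1<r_0<r_2$ for which there is an affine function $l$, positive on $[r_1,r_2]$, with $l<g$ at $r_1,r_2$ and $l>g$ at $r_0$. Let $D=\{r_1<r<r_2,\ 0<z<l(r)\}$. Its bottom and lateral sides lie in $U$, where $u=0$ and $p=0$. After a cutoff inside $U$, we may therefore use in \eqref{euler} the field
\[
X=\eta(l(r)-z)\,n\,\mathbf 1_D,\qquad n=(l',-1),\qquad\eta(s)=s_+^2e^{|l'|s/r_1}.
\]
This gives
\[
\int_D\big[r\eta'(u\cdot n)^2+p\,(r\eta'|n|^2+l'\eta)\big]=0.
\]
Both coefficients are positive in $D$, so $p=0$ and $u\cdot n=0$ there. The second relation says that $v$ is constant along segments parallel to the top side. These segments end in $U$, so $v=0$ in $D$. Then $\chi=2p+|u|^2=0$ in $D$, contradicting $g(r_0)<l(r_0)$.
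\end{proof}

\begin{proposition}\label{exist}
The pair $(K,v)$ is a hollow vortex ring with speed $W$.
\end{proposition}

\begin{proof}
By Lemmas \ref{slit}, \ref{interval} and \ref{onesided}, $U\ne\emptyset$. Let $(a',b')$ be a component of $\{g>0\}$, and suppose $b'<b$. Use polar coordinates at $(b',0)$. Near this point $v$ vanishes on $\vartheta=0$. By concavity it also vanishes for $\pi-\alpha\le\vartheta\le\pi$, with some $\alpha>0$. Let $\lambda=\pi/(\pi-\alpha/2)>1$. Comparing the subharmonic function $r^{-1/2}v$ with $C\rho^\lambda\sin(\lambda(\vartheta+\alpha/4))$ in the remaining sector gives $v\le C\rho^\lambda$. Testing $Lv=r\mu$ with a cutoff function, we obtain
\[
\mu(D_\rho)\le C\rho^\lambda,\qquad D_\rho=(b'-\rho,b'+\rho)\times(-\rho,\rho).
\]

On the other hand, $|D\chi|(D_\rho)\ge\rho$ for small $\rho$. Indeed, if $g<\rho$ almost everywhere in $(b'-\rho,b')$, then $\chi$ jumps on almost every vertical section over this interval. If not, it jumps on almost every horizontal section, because one of $g(b'\pm)$ is zero. This contradicts \eqref{bv}.

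Hence $b'=b$, and likewise $a'=a$. So $K=\overline U$ is convex with interior points, and Lemma \ref{smooth} applies. The condition at infinity holds because $\varphi$ is the potential of $\mu/r$.
\end{proof}

\section{Geometry and nondegeneracy of an arbitrary ring}\label{S4}

Let $(K,v)$ be any hollow vortex ring. Parametrize $\partial K$ counterclockwise by arclength $s$, and write
\[
\nu=(\cos\theta,\sin\theta),\qquad\tau=(-\sin\theta,\cos\theta),\qquad\kappa=\theta_s.
\]
We have $v_\nu=\pm r$ and $\mu=\pm ds$, with a constant sign. Put
\[
E=\int_\Pi r^{-1}|\nabla\psi|^2,\qquad V=\int_Kr,\qquad I=\tfrac12\int r^2\,d\mu.
\]

\begin{lemma}\label{ident}
We have $\mu=ds$, $k>0$, $0<W<1$, and
\begin{equation}\label{ids}
E-V=\tfrac43k\Gamma,\qquad3WI=k\Gamma+3V.
\end{equation}
\end{lemma}

\begin{proof}
Testing with $\psi$ gives $E=k\Gamma+WI$. For $X=ze_z$ or $X=x$, integrate the divergence of $r^{-1}(|\nabla\psi|^2X-2(X\cdot\nabla\psi)\nabla\psi)$ on both sides of $\partial K$. There is no contribution from the axis or infinity, and we find
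\[
\int\big[|\nabla\psi|^2\dv(X/r)-2r^{-1}\nabla\psi\cdot(DX)\nabla\psi\big]=\int_K\dv(rX)-2W\int rX^r\,d\mu.
\]
The two choices of $X$ give
\[
E-V=2\int r^{-1}\psi_z^2>0,\qquad4WI=E+3V.
\]
These imply \eqref{ids}. They also show that $W>0$ and $I>0$, so $\mu=ds$ and $k>0$.

The Cartesian components of $u$ are harmonic, and $u+We_z=O(|x|^{-3})$. So $u^z$ has mean $-W$ on all large spheres. If $W\ge1$, then $|u|\le W$ by the maximum principle, which forces $u\equiv-We_z$. This field is not tangent to $\partial T$.
\end{proof}

In particular $v>0$ off $K$. Differentiating $\nabla v=r\nu$ along $\partial K$ and using $Lv=0$, we get $D^2v\,\nu=e_r-\kappa r\nu$. With $Z=2v-x\cdot\nabla v$, it follows that on $\partial K$
\begin{equation}\label{bdry}
\partial_\nu|u|=-\kappa,\qquad(\partial_\nu+\kappa)v_z=(\partial_\nu+\kappa)Z=0,\qquad r\,\partial_\nu u^r=(r\cos\theta)_s.
\end{equation}

\begin{lemma}\label{geom}
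We have $|\nabla v|\le r$ and $\kappa>0$. After a translation, $v$ is even in $z$ and $v_z>0$ in $\Omega^+=(\Pi\setminus K)\cap\{z>0\}$.
\end{lemma}

\begin{proof}
The function $|u|^2$ is subharmonic in $\R^3\setminus T$ and $W<1$. So $|u|<1$ in the fluid. Hopf's lemma and \eqref{bdry} give $\kappa>0$.

For the symmetry we follow \cite{Se,Re}. Lower the line $z=\lambda$ from the top of $K$. Stop when the reflected cap touches $\partial K$ at a point $P$ below the line, or when the line meets $\partial K$ orthogonally at a point $P$. In the connected set $(\Pi\cap\{z<\lambda\})\setminus K$, the function $w=v(r,2\lambda-z)-v(r,z)$ solves $Lw=0$. It is nonnegative on the boundary and tends to zero at infinity, so $w\ge0$.

In both cases $w$ and $\nabla w$ vanish at $P$. In the second case $D^2w(P)=0$ as well, since $\nu=\pm e_r$ gives $v_{rz}(P)=0$. By Hopf's lemma or Serrin's corner lemma, $w\equiv0$. Translate so that $\lambda=0$. Then $v_z=r\sin\theta>0$ on the upper boundary of $K$, and the maximum principle gives the last claim.
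\end{proof}

Let $\gamma$ be the upper half of $\partial K$. It runs from $(b,0)$ to $(a,0)$ as $\theta$ increases from $0$ to $\pi$. Define
\[
\mathcal H=\Big\{\zeta:\int_{\Omega^+}\Big[\frac{|\nabla\zeta|^2}r+\frac{\zeta^2}{r^3}\Big]<\infty\Big\},\qquad
Q(\zeta)=\int_{\Omega^+}\frac{|\nabla\zeta|^2}r-\int_\gamma\frac{\kappa\zeta^2}r\,ds.
\]
By Hardy's inequality the Dirichlet integral alone gives an equivalent norm on $\mathcal H$. The trace into $L^2(\gamma)$ is compact. Since $Lv_z=0$ and \eqref{bdry} holds, we have
\begin{equation}\label{stable}
Q(\xi)=\int_{\Omega^+}r^{-1}v_z^2\,|\nabla(\xi/v_z)|^2>0
\end{equation}
whenever $\xi\ne0$ is supported in a compact subset of $\{r>0,\ z>0\}$. The support may meet $\gamma$. This stability on one side is the linear counterpart of Lemma \ref{onesided}. It leads to the central estimate of the paper.

\begin{proposition}\label{gap}
If $\zeta\in\R\oplus\mathcal H$, $\zeta\neq0$ and $\int_\gamma r^{-1}\kappa\zeta\,ds=0$, then $Q(\zeta)>0$.
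\end{proposition}

\begin{proof}
For $t\ge0$ let
\[
\lambda(t)=\min\Big\{\int_{\Omega^+}\frac{|\nabla\zeta|^2}r:\ \zeta\in\R\oplus\mathcal H,\ \int_\gamma\frac{\kappa\zeta}{r+t}\,ds=0,\ \int_\gamma\frac{\kappa\zeta^2}{r+t}\,ds=1\Big\}.
\]
This function is continuous and tends to infinity with $t$. We must show that $\lambda(0)>1$. If not, choose $t\ge0$ with $\lambda(t)=1$. A minimizer $\zeta$, extended evenly in $z$, is smooth up to $\partial K$ and satisfies
\begin{equation}\label{eig}
L\zeta=0\ \text{ off }K,\qquad\frac{\zeta_\nu}r+\frac{\kappa\zeta}{r+t}=0\ \text{ on }\partial K.
\end{equation}
Moreover $\zeta=c+r^2\xi$, where $c$ is constant and $\xi$ is a decaying harmonic function in an exterior domain of $\R^5$.

\smallskip
\textit{Step 1. $\zeta$ changes sign exactly once on $\gamma$.}

If $c\ne0$, all but one of the nodal domains of $\zeta$ in $\Omega^+$ lie in a compact subset of $\Pi$. So for any $c$, the restriction $\zeta_D$ to a nodal domain $D$ belongs to $\R\oplus\mathcal H$. Testing with it gives
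\begin{equation}\label{nodal}
\int_{\Omega^+}\frac{|\nabla\zeta_D|^2}r=\int_\gamma\frac{\kappa\zeta_D^2}{r+t}\,ds.
\end{equation}
If there were three nodal domains, a combination of two restrictions would be a minimizer vanishing on the third. Unique continuation forbids this. Hence $\{\zeta>0\}$ and $\{\zeta<0\}$ are connected in $\Omega^+$.

Suppose three points of $\gamma\cap\{z>0\}$ carry alternating signs, say $-,+,-$. Join the outer two by a simple arc in $\{\zeta<0\}\cap\Omega^+$. Together with a subarc of $\gamma$, it encloses $D=\{\zeta>0\}$. Thus $\zeta_D$ has compact support in $\{r>0,\ z>0\}$. But \eqref{nodal} gives $Q(\zeta_D)\le0$, contradicting \eqref{stable}. Since $\zeta$ has weighted mean zero, we may therefore assume that along $\gamma$ first $\zeta\le0$ and then $\zeta\ge0$.

\smallskip
\textit{Step 2. The velocity potential of $\zeta$ is positive.}

As $\Omega^+$ is simply connected, there is $\Phi$ with $\nabla\Phi=(-\zeta_z,\zeta_r)/r$. It satisfies $\Delta_3\Phi=0$, is smooth across the axis, and has $\nabla\Phi=O(|x|^{-3})$. On $\gamma$, by \eqref{eig},
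\begin{equation}\label{conj}
\Phi_s=-\frac{\kappa\zeta}{r+t},\qquad r\Phi_\nu=-\zeta_s.
\end{equation}
The function $\Phi$ is constant on each of the two parts of $\{z=0\}\setminus K$. The constants agree because $\int_\gamma\Phi_s\,ds=0$, and we take them to be zero. Then $\Phi=O(|x|^{-2})$. By Step 1, $\Phi$ first increases and then decreases along $\gamma$. So $\Phi\ge0$ and $\Phi\not\equiv0$ on $\gamma$, and $\Phi>0$ in $\Omega^+$.

\smallskip
\textit{Step 3. Comparison with the radial velocity.}

The function $u^r=v_z/r$ is positive in $\Omega^+$, vanishes on $z=0$, and equals $\sin\theta$ on $\gamma$. It satisfies $\dv(r\nabla u^r)=u^r/r$ and $u^r=O(r(1+|x|)^{-4})$. Apply Green's formula with \eqref{bdry} and \eqref{conj}. Since $\Phi$ and $\sin\theta$ vanish at the ends of $\gamma$,
\begin{align*}
0<\int_{\Omega^+}\frac{\Phi u^r}r
&=-\int_\gamma\big[\Phi\,(r\cos\theta)_s+\zeta_s\sin\theta\big]ds
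=\int_\gamma(r\Phi_s+\kappa\zeta)\cos\theta\,ds\\
&=-t\int_\gamma\Phi_s\cos\theta\,ds
=-t\int_\gamma\Phi\kappa\sin\theta\,ds\le0.
\end{align*}
This contradiction completes the proof.
\end{proof}

\begin{proposition}\label{nondeg}
Let $\zeta$ be even in $z$, with $\zeta|_{\Omega^+}\in\mathcal H$. If $L\zeta=0$ off $K$ and $\zeta_\nu+\kappa\zeta=0$ on $\partial K$, then $\zeta=0$.
\end{proposition}

\begin{proof}
We have $Q(\zeta,\xi)=0$ for all $\xi\in\mathcal H$. By \eqref{bdry} and $LZ=0$, also $Q(Z,\xi)=0$ for all $\xi\in\mathcal H$. Now $Z-2k=r^2x\cdot\nabla\varphi$ belongs to $\mathcal H$. Hence
\[
-2k\int_\gamma r^{-1}\kappa\zeta\,ds=Q(\zeta,2k)=Q(\zeta,Z)-Q(\zeta,Z-2k)=0.
\]
Since $k>0$ and $Q(\zeta)=0$, Proposition \ref{gap} gives $\zeta=0$.
\end{proof}

\section{Asymptotic analysis as $W\to0$ and the proof of Theorem \ref{main}}\label{S5}

We call a ring \emph{normalized} if it is even in $z$ and $k=1$. By Lemmas \ref{ident} and \ref{geom}, every ring can be normalized and is a convex solution.

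\begin{lemma}\label{branch}
Near any normalized ring, in the $C^{2,\alpha}$ topology, the normalized rings form a smooth curve parametrized by $W$, and $d\Gamma/dW=\frac32I>0$. A normalized ring of speed $W_0$ continues uniquely to a curve defined on $(0,W_0]$.
\end{lemma}

\begin{proof}
Describe nearby cross-sections by even normal displacements $\delta\in C^{2,\alpha}(\partial K)$. For each $(\delta,W)$ solve the exterior Dirichlet problem for $\varphi$ in $\R^5$, with boundary value $W/2+r^{-2}$. Then
\[
(\delta,W)\mapsto r^{-1}|\nabla v|-1,
\]
pulled back to $\partial K$, is a smooth map into the even functions of $C^{1,\alpha}(\partial K)$. By \eqref{bdry}, its derivative in $\delta$ is $r^{-1}(\zeta_\nu+\kappa\zeta)$, where $\zeta\in\mathcal H$ is the even solution of $L\zeta=0$ with $\zeta=-r\delta$ on $\partial K$. Up to positive factors this is the exterior Dirichlet to Neumann map plus a compact operator, so it is Fredholm of index zero. By Proposition \ref{nondeg} it is an isomorphism. The implicit function theorem gives the local curve, whose members are smooth by Lemma \ref{smooth}.

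By Hadamard's formula, the derivatives of $E$ and $V$ in the direction $\delta$ both equal $\int_{\partial K}r\delta\,ds$. For fixed $K$ we have $\partial_WE=2I$. So \eqref{ids} gives $\frac43\,d\Gamma/dW=2I$.

In particular $\Gamma$ stays bounded as $W$ decreases to any $W_1>0$. By Lemma \ref{box} the cross-sections stay in a compact subset of $\Pi$. A subsequence converges to a convex solution $(K,v)$ with $v=1$ on the axis, so $v>0$ off $K$. By Lemma \ref{slit}, $K$ has interior points. By Lemma \ref{smooth} the limit is a normalized ring and the convergence is smooth. The local result at this ring continues the curve past $W_1$.
\end{proof}

Along such a curve, \eqref{ids} gives $\Gamma\le3WI\le\frac32Wb^2\Gamma$. Thus $b\to\infty$ as $W\to0$, while the perimeter $\Gamma$ remains bounded. Hence the aspect ratio
\[
R=\frac{b+a}{b-a}
\]
tends to infinity. Dilate the ring so that $a=R-1$ and $b=R+1$. For the dilated ring put
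\[
y=(r-R,z),\qquad\sigma=1+y_1/R,\qquad w=v/R.
\]
Then $w$ is a convex solution with weight $\sigma$, and $|\nabla w|\le\sigma$.

\begin{lemma}\label{disc}
As $W\to0$, the rescaled cross-sections converge smoothly to the unit disc, and $w\to\log|y|$ locally smoothly up to the boundary.
\end{lemma}

\begin{proof}
First make the same rescaling with the diameter normalized to be one. The weights still tend to $1$. A subsequence converges to a convex solution $(K_0,w_0)$ with $K_0$ compact. The flux of $\nabla w/\sigma$ around the cavity equals the perimeter, which is at least $2$. So $w_0\ne0$, and hence $w_0>0$ off $K_0$. By Lemmas \ref{slit} and \ref{smooth}, $\partial K_0$ is analytic and $|\nabla w_0|=1$ on it.

Let $G$ map the exterior of $K_0$ conformally onto that of the unit disc. Then $w_0=c\log|G|$ for some $c>0$. The bounded harmonic function $\log|G'|$ is constant on $\partial K_0$, hence constant. So $K_0$ is a disc. It follows that the ratio of the diameter to $b-a$ tends to one, and Lemma \ref{smooth} gives the result.
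\end{proof}

The next lemma is a version of the local uniqueness in \cite{MS} that needs no rate of convergence.

\begin{lemma}\label{thin}
Let $w$ and $\tilde w$ be two sequences of rescaled rings with the same aspect ratios $R\to\infty$, both converging as in Lemma \ref{disc}. Then $w=\tilde w$ for large $R$.
\end{lemma}

\begin{proof}
For $0\le t\le2$ define $P(\vartheta,t)$ by $w(Pe^{i\vartheta})=t$, and define $\tilde P$ likewise. Both converge smoothly to $e^t$. They solve the same quasilinear elliptic equation, with the same boundary condition
\begin{equation}\label{obl}
1+P_\vartheta^2/P^2=(1+R^{-1}P\cos\vartheta)^2P_t^2\qquad\text{at }t=0.
\end{equation}
Suppose $m=\|P-\tilde P\|_\infty+|W-\tilde W|$ is positive along a subsequence. Then $Y=(P-\tilde P)/m$ solves a homogeneous linear oblique derivative problem with smoothly converging coefficients. By Schauder estimates, $Y$ is bounded in $C^3(\{0\le t\le3/2\})$. In particular the two free boundaries are at $C^1$ distance at most $Cm$.

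To control the far field, write $\psi(x)=\int_{\partial K}\mathcal G(x,x')\,ds(x')$, where
\[
\mathcal G=\frac{\sqrt{rr'}}{2\pi}\,h\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad h(\rho)=\int_0^\pi\frac{\cos\beta\,d\beta}{\sqrt{2-2\cos\beta+\rho}}.
\]
As $\rho\to0$ we have $h=O(|\log\rho|)$, $h'=O(\rho^{-1})$ and $h''=O(\rho^{-2})$, see \cite[Section 2]{FS}. So for $|y'|\le3/2$ and $2\le|y|\le R/2$,
\[
|\nabla_x\mathcal G|+|\nabla_x\nabla_{x'}\mathcal G|\le CR/|y|.
\]
Subtracting the two representations gives
\begin{equation}\label{far}
\big|\nabla(w-\tilde w)-(W-\tilde W)\sigma e_1\big|\le Cm/|y|\qquad\text{for }2\le|y|\le R/2.
\end{equation}
Also, for $1/2\le t\le2$ the mean value theorem gives
\begin{equation}\label{link}
m^{-1}(w-\tilde w)(Pe^{i\vartheta})=-(e^{-t}+o(1))\,Y(\vartheta,t).
\end{equation}

Hence, along a subsequence, $(W-\tilde W)/m\to\omega$, and $(w-\tilde w)/m$ converges locally uniformly in $|y|>2$ to a harmonic function $\zeta$. By \eqref{far}, $\nabla\zeta=\omega e_1+O(1/|y|)$. By \eqref{link} and the $C^3$ bound, $Y$ converges uniformly on $0\le t\le2$ to some $Y_0$. Thus
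\[
\|Y_0\|_\infty+|\omega|=1.
\]

The limiting equation for $Y_0$ says that $\zeta(e^{t+i\vartheta})=-e^{-t}Y_0$ extends $\zeta$ harmonically to $|y|>1$. The linearization of \eqref{obl} is $\partial_tY_0=0$ at $t=0$. With $\rho=|y|$, this reads $\zeta_\rho+\zeta=0$ on $\rho=1$. Since $\zeta$ is even in $\vartheta$,
\[
\zeta=A+B\log\rho+\omega\rho\cos\vartheta+\sum_{n\ge1}c_n\rho^{-n}\cos n\vartheta.
\]
The boundary condition gives $A+B=0$, $\omega=0$, and $c_n=0$ for $n\ge2$. Both free boundaries pass through $(\pm1,0)$, so $\zeta(\pm1,0)=0$ and $A=c_1=0$. Thus $Y_0=0$ and $\omega=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (II) follows from Lemmas \ref{ident}, \ref{geom} and \ref{smooth}.

For (I), take two normalized rings of speed $W_0$ and continue both to $(0,W_0]$ by Lemma \ref{branch}. The aspect ratio is continuous on each curve and tends to infinity as $W\to0$. So every large value $R$ is attained on both curves, at speeds that tend to zero as $R\to\infty$. By Lemmas \ref{disc} and \ref{thin}, for large $R$ these two rings are dilations of each other. They therefore have the same speed, and they coincide because both have $k=1$. The set of speeds at which the two curves agree is thus nonempty. It is closed, and it is open by Lemma \ref{branch}. Hence it contains $W_0$.

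Finally, Proposition \ref{exist} provides a normalized ring for each $W\in(0,1)$. Part (III) follows from (I) and Lemma \ref{branch}.
\end{proof}

\section{Asymptotic analysis as $W\to1$ and the proof of Theorem \ref{jet}}\label{S6}

Let $\ell=\max_{K_W}z$. We first show that the ring becomes long, and that its front stays at a distance from the axis comparable to the inner radius $a$.

\begin{lemma}\label{long}
We have $\ell/b\to\infty$ as $W\to1$. Moreover $\operatorname{dist}((0,\ell),K_W)\le Ca$, with $C$ independent of $W$.
\end{lemma}

\begin{proof}
Suppose $\ell\le Cb$ along a sequence, and dilate so that $b=1$. The tori then lie in the cylinder $\{r\le1,\ |z|\le C\}$. We have $|u|\le1$, and the mean of $u^z$ over large spheres is $-W\to-1$. So the limiting harmonic field equals $-e_z$ outside the cylinder. The limit of $v$ there is $k_0+r^2/2$ with $k_0\ge0$. This contradicts $v(1,0)=0$ and $|\nabla v|\le r$.

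For $|z|<\ell$, let $r_-(z)$ be the least $r$ with $(r,z)\in K_W$. Put $p=\frac12(1-|u|^2)$. Since $p=0$ and $u\cdot\nu=0$ on the free boundary, the momentum flux through the hole,
\[
M=\int_0^{r_-(z)}\big[(u^z)^2+p\big]r\,dr=\frac12\int_0^{r_-(z)}\big[1+(u^z)^2-(u^r)^2\big]r\,dr,
\]
does not depend on $z$. The integrand is nonnegative, and taking $z=0$ gives $M\le a^2/2$.

Let $\rho=\operatorname{dist}((0,z),K_W)$. The gradient estimate for harmonic functions gives $|u^r(r,z)|\le Cr/\rho$ for $r\le\rho/2$. Hence $M\ge c\rho^2$, so $\rho\le Ca$. Now let $z\to\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jet}]
Let $W_j\to1$. Translate by $-\ell e_z$ and dilate by $1/a$. The new cross-sections $K_j$ lie in $\{r\ge1,\ z\le0\}$. Their flux constants are $a^{-2}\le1/2$, by the bound $|\nabla v|\le r$. By Lemma \ref{long}, they meet a fixed ball and contain the points $(1,-\ell/a)$, where $\ell/a\to\infty$.

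A subsequence therefore converges to a convex solution $(K_\infty,v)$ with flux constant $k_\infty\le1/2$. The set $K_\infty$ is nonempty and is mapped into itself by downward translations. Since $\mu_j$ is arclength on $\partial K_j$, its limit is not zero. Hence $v>0$ in the connected set $\Pi\setminus K_\infty$. By Lemmas \ref{slit} and \ref{smooth}, $K_\infty$ has interior points, the convergence is smooth, and (I) holds.

We shall use the following consequence of \eqref{bdry} and Hopf's lemma. Suppose a smooth convex solution with $\sigma=r$ has $|u|\le1$, and $\kappa=0$ at some point. Then $|u|\equiv1$ in the adjacent component of the fluid. A harmonic field of constant length is constant, so $u=\pm e_z$ there, and the adjacent free boundary is vertical. Since $K_\infty$ is bounded above, this shows that $\kappa>0$ on $\partial K_\infty$.

As $t\to\infty$, the sets $K_\infty+te_z$ converge to a vertical strip or half plane with inner radius $a_\infty\ge1$. By Lemma \ref{smooth} and the observation above, the limiting flow in $r<a_\infty$ is $e_z$. Thus $k_\infty=a_\infty^2/2$, which forces $a_\infty=1$. This proves (II).

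As $\rho\to0$, the sets $\rho K_\infty$ converge to the recession cone of $K_\infty$. This cone lies in $\{r\ge0,\ z\le0\}$ and contains $-e_z$. If it had interior points, Lemma \ref{smooth} would give a smooth solution whose free boundary is a nonvertical ray. This was just excluded. So the cone is the ray spanned by $-e_z$. Consequently $K_\infty\cap\{z\ge-t\}$ is compact for each $t$, and $\theta$ takes all values in $(0,\pi)$ on $\partial K_\infty$.

Fix a small $\delta>0$ and a point of $\partial K_\infty$ with $0<\theta<\delta$. Smooth convergence near this point and convexity give a radius $\rho_\delta$ with the following property for large $j$. Outside the two balls of radius $\rho_\delta$ centered at $0$ and $x_j=-2(\ell/a)e_z$, the boundary of the convex hull of $T_j$ is part of $\partial T_j$ and has $|\theta|<\delta$. On this part $u_j^z=-\cos\theta\le-\cos\delta$. The maximum principle outside the hull and the two balls gives
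\[
1+u_j^z\le(1-\cos\delta)+(1-W_j)+\frac{2\rho_\delta}{|x|}+\frac{2\rho_\delta}{|x-x_j|}.
\]
Let $j\to\infty$, then $|x|\to\infty$, and then $\delta\to0$. We obtain $u^z\to-1$ at infinity outside the convex hull of $T_\infty$. Since $|u|\le1$, this is (III).
\end{proof}

\end{document}
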